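# Blow-up in the plane is always of type I for heat equations with exponential nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonnegative solution of $u_t=\Delta u+e^u$ in two space dimensions that blows up at time $T$ satisfies $\|u(t)\|_\infty=-\log(T-t)+o(1)$. We assume no symmetry, no monotonicity in time and no convexity of the domain. The result extends to non scale invariant nonlinearities such as $e^{u^p}$, throughout the Trudinger–Moser subcritical range $0<p<2$. We also prove uniform ODE behavior, absence of boundary blow-up, and a Liouville theorem for ancient solutions.

## 1. Introduction

Let $\Omega$ be $\mathbb R^2$ or a uniformly smooth planar domain, possibly unbounded or nonconvex. Consider the maximal classical solution of
$$u_t=\Delta u+f(u)\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega,\qquad u(0)=u_0,\quad 0\le u_0\in L^\infty(\Omega). \tag{1.1}$$
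We assume that $f\in C^1([0,\infty))$ is nonnegative, is positive for large arguments, and satisfies
$$\frac{f'(u)}{f(u)}\sim\kappa u^{p-1}\quad(u\to\infty)\qquad\text{for some }\kappa>0,\ 0<p<2. \tag{H}$$
Examples are $e^u$, $(1+u)^\alpha e^{u^p}$ for large $u$, and $e^uL(e^u)$ with $sL'(s)/L(s)\to0$. Put
$$\Phi(u)=\int_0^uf(\xi)\,d\xi,\qquad G(u)=\int_u^\infty\frac{d\xi}{f(\xi)}.$$
If $T<\infty$, then $\|u(t)\|_\infty\to\infty$. Blow-up is of *type I* if $G(\|u(t)\|_\infty)\ge c(T-t)$ near $T$ for some $c>0$, and of *type II* otherwise. For the solid fuel ignition model $f=e^u$, type I means $\|u(t)\|_\infty\le-\log(T-t)+C$.

### Previous results

For Sobolev subcritical powers, type I blow-up goes back to Giga and Kohn [GK2]; see [Q, MTZ] for general domains. For $f=e^u$ in dimension $n$, it was known in the following settings:

- solutions with $u_t\ge0$ (Friedman and McLeod [FM]);
- $n=1$ (Herrero and Velázquez [HV]);
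- radial solutions with $3\le n\le9$ (Fila and Pulkkinen [FP]; Ji, Li and Chen [JLC]; see Fujishima and Kan [FK] for more general $f$).

Souplet [S] records as an open problem whether type II blow-up can occur for $e^u$. To our knowledge, it had not been excluded for general solutions in any dimension $n\ge2$. In the plane, the asymptotic results of Liu [L], Chabi [C], and Fujishima, Ichiya and Ioku [FII] all assume either $u_t\ge0$ or type I blow-up.

### New results

We settle the problem in the plane, with the sharp constant.

**Theorem 1.** *Assume (H) and $T<\infty$. Then*
$$\lim_{t\to T}\frac{G(\|u(t)\|_\infty)}{T-t}=1.$$

**Theorem 2.** *Under the same assumptions, for every $\varepsilon>0$ there is $C_\varepsilon$ such that, in $\overline\Omega\times[T/2,T)$,*
$$|\nabla u|^2\le\varepsilon\Phi(u)+C_\varepsilon,\qquad\text{and}\qquad |u_t-f(u)|\le\varepsilon f(u)\ \text{ wherever }u\ge C_\varepsilon. \tag{1.2}$$
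*Consequently:*

*(a) $u$ stays bounded in a fixed neighborhood of $\partial\Omega$;*

*(b) $\|u(t)\|_\infty$ is strictly increasing near $T$;*

*(c) at each blow-up point $a$, $G(u(a+y\sqrt{T-t},t))/(T-t)\to1$ locally uniformly in $y$.*

Part (b) answers, for this class of equations, the monotonicity question of Quittner and Souplet [QS]. Part (c) was known for type I solutions under a quantitative condition on $f$ [FII]. Theorem 1 also supplies the hypothesis of [C, Remark 3.3]. Thus, for $f\ge0$, the radial profile theorems of [C] hold in the plane without the assumption $u_t\ge0$.

The proofs use the following exponential counterpart of the Liouville theorems of [MZ, WWW].

**Theorem 3.** *Let $U$ be a classical solution of $U_t=\Delta U+e^U$ in $\mathbb R^2\times(-\infty,0)$, bounded above on $\mathbb R^2\times(-\infty,t]$ for each $t<0$. Suppose that for some $\Lambda<\infty$,*
$$\int_{\mathbb R^2}\Big(\tfrac12|\nabla U|^2-e^U\Big)(x,t)\,e^{-|x-a|^2/4\tau}\,dx\le\Lambda\qquad(a\in\mathbb R^2,\ t<0,\ \tau>0). \tag{1.3}$$
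*Then $U=-\log(T_*-t)$ for some $T_*\ge0$.*

Condition (1.3) cannot be dropped, because of the steady state $\log\big(8/(1+|x|^2)^2\big)$. We make no claim for $p\ge2$ or $n\ge3$.

### Method

We build on the idea of Chabi [C]. In similarity variables one measures $u$ against the ODE solution $G^{-1}(T-t)$. The non scale invariant part of $f$ then disappears in the limit, and a sign condition on $u_t$ eliminates nontrivial limits. In [C], both compactness and the sign come from the hypothesis $u_t\ge0$. Here we derive both.

Compactness comes from a Gaussian energy without the linear term of the Giga–Kohn functional. In dimension two its derivative has a coercive part and no boundary term. We show that this energy cannot become large, by a "sup + inf" argument in the spirit of Brezis–Merle [BM] and Shafrir [Sh]. The sign is recovered for the ancient limit, using the auxiliary function of [FM].

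Besides standard linear elliptic and parabolic estimates, we use two known results.

- **Chen–Li [CL].** If $-\Delta V=e^V$ in $\mathbb R^2$ and $\int e^V<\infty$, then $\int e^V=8\pi$.
- **Trudinger's inequality.** On a bounded smooth planar domain, $\int\exp(c|z|^{\nu})$ is bounded on bounded subsets of $H^1$, for all $c>0$ and $0<\nu<2$.

## 2. Preliminaries

Fix $u_*\ge1$ such that $f,f'>0$ on $[u_*,\infty)$, and redefine $G$ to equal $G(u_*)$ on $[0,u_*]$. Put
$$\ell(u)=u^{1-p}/\kappa,\qquad\gamma=2/p-2>-1.$$
Since $\ell'\to0$, (H) gives $(\ell f)'\sim f$ and $(\ell/f)'\sim-1/f$. Hence, as $u\to\infty$,
$$\Phi\sim\ell f,\qquad G\sim\ell/f,\qquad f'G\to1,\qquad\ell(u)=o(u),\qquad\ell^2\sim c\,|\log G|^\gamma. \tag{2.1}$$
Each $g\in\{f,\Phi,1/G\}$ therefore satisfies $g'/g\sim1/\ell$, so that
$$\frac{g(M+\ell(M)z)}{g(M)}\to e^z\qquad(M\to\infty). \tag{2.2}$$
By eventual monotonicity of $g$, this convergence is uniform for $-M/\ell(M)\le z\le Z$, for each fixed $Z$. Also, along any sequence with $M\to\infty$, the ratio $g(N)/g(M)$ is bounded above if and only if $(N-M)/\ell(M)$ is.

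For every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$\Phi(v)\le\varepsilon(v-b)_+f(v)+C_\varepsilon(1+\Phi(b))\qquad(v,b\ge0). \tag{2.3}$$
Indeed, it suffices to consider large $v$. If $v-b\ge2\ell(v)/\varepsilon$, use (2.1). Otherwise (2.2) gives $\Phi(v)\le C_\varepsilon\Phi(b)$.

Throughout, $r=|y|$ and $\rho=e^{-r^2/4}$.

**Lemma 4.** *If a Lipschitz function $z$ on $\mathbb R^2$ vanishes on a subset of $B_2$ of measure at least $\mu>0$, then*
$$\int(1+r^4)z^2\rho\le C_\mu\int r^2|\nabla z|^2\rho.$$
*The same inequality holds, with an absolute constant, for $z=v-b$, where $v$ is Lipschitz and $b$ is a median of $v$ on $B_{1/2}$.*

*Proof.* Take $0<r_1\le1/2$ with $\pi r_1^2\le\mu/2$, and let $\mathcal A=\{r_1<r<5\}$. We have
$$\operatorname{div}\big((1-r^2)y\rho\big)=\big(2-\tfrac92r^2+\tfrac12r^4\big)\rho,$$
which is at least $\frac14(1+r^4)\rho$ outside $\mathcal A$. Multiply by $z^2$, integrate by parts, and use $(1-r^2)^2\le1+r^4$ with Young's inequality. This gives
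$$\int(1+r^4)z^2\rho\le C\int r^2|\nabla z|^2\rho+C\int_{\mathcal A}z^2.$$
Poincaré's inequality on $\mathcal A$ controls the last term. For the second assertion, apply the first to $(v-b)_\pm$. ∎

## 3. An upper bound for the Gaussian energy

Let $u$ solve (1.1) with $T<\infty$. On compact time intervals in $(0,T)$, the functions $u,\nabla u,D^2u,u_t$ are bounded and continuous up to the boundary. Define
$$\mathcal F(a,t,\tau)=\int_\Omega\Big(\tfrac12|\nabla u|^2-\Phi(u)\Big)(x,t)\,e^{-|x-a|^2/4\tau}\,dx.$$

**Proposition 5.** *There are $C,\tau_0>0$ such that $\mathcal F(a,t,\tau)\le C|\log\tau|^\gamma$ for all $a\in\overline\Omega$, $T/2\le t<T$ and $0<\tau\le\tau_0$.*

### 3.1. A differential inequality

Fix $a\in\overline\Omega$ and $T'>0$, where $T'$ may exceed $T$. Constants in this section, and the meaning of "large $s$", are independent of $a$ and $T'$.

For $t=T'-e^{-s}\in(0,T)$ and $x=a+e^{-s/2}y$, set
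$$v(y,s)=u(x,t),\qquad h=e^{-s}u_t(x,t),\qquad q=e^{-s}f(v)$$
on $\Omega_s=e^{s/2}(\Omega-a)$, and extend these functions by zero. Then
$$-\Delta v=q-h\quad\text{in }\Omega_s. \tag{3.1}$$
Put
$$F(s)=\mathcal F(a,t,e^{-s})=\int\big(\tfrac12|\nabla v|^2-e^{-s}\Phi(v)\big)\rho,\qquad D(s)=\int\big(h^2+r^2|\nabla v|^2\big)\rho.$$

We differentiate in the original variables, where no boundary term appears because $u_t=0$ on $\partial\Omega$. With $K=e^{-|x-a|^2/4(T'-t)}$,
$$\frac{dF}{dt}=\int_\Omega\Big[-u_t^2K-u_t\nabla u\cdot\nabla K+\big(\tfrac12|\nabla u|^2-\Phi(u)\big)K_t\Big]dx.$$
Since $dx=e^{-s}dy$, this reads
$$F'(s)=\int\Big(-h^2+\tfrac12h\,y\cdot\nabla v-\tfrac18r^2|\nabla v|^2+\tfrac14r^2e^{-s}\Phi(v)\Big)\rho.$$
Using $\frac12|h|\xi\le\frac23h^2+\frac3{32}\xi^2$, we obtain
$$F'\le-\tfrac1{32}D+\tfrac14\int r^2e^{-s}\Phi(v)\rho. \tag{3.2}$$

Call $s$ an *interior time* if $B_1\subset\Omega_s$, and let $b\ge0$ be a median of $v(\cdot,s)$ on $B_{1/2}$. Otherwise call $s$ a *boundary time*, and let $b=0$. At large boundary times, $|B_2\setminus\Omega_s|$ is bounded below by a positive constant. In both cases Lemma 4 gives
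$$\int(1+r^4)(v-b)^2\rho\le CD. \tag{3.3}$$
The function $z=(v-b)_+$ vanishes on $\partial\Omega_s$. Testing (3.1) with $r^2z\rho$ and using (3.3), we get
$$\int r^2zq\rho=\int\Big(r^2zh+r^2|\nabla z|^2+\big(2-\tfrac12r^2\big)z\,y\cdot\nabla v\Big)\rho\le CD. \tag{3.4}$$
Combining (3.2), (3.4) and (2.3) with a small $\varepsilon$ yields the basic inequality
$$F'\le-\tfrac1{64}D+C_1e^{-s}(1+\Phi(b)). \tag{3.5}$$
At interior times we may also test (3.1) with a cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. This gives
$$\int_{B_{1/2}}q\le C\sqrt D. \tag{3.6}$$

### 3.2. Interior times

**Lemma 6.** *There are $A,c>0$ such that, at all large interior times, $F(s)\ge As^\gamma$ implies $F'(s)\le-cs^\gamma$.*

*Proof.* Let $\psi=G^{-1}(e^{-s})$ be the ODE solution, and let $\beta=\ell(\psi)$. By (2.1),
$$e^{-s}f(\psi)\sim\beta,\qquad e^{-s}\Phi(\psi)\sim\beta^2,\qquad\beta^2\asymp s^\gamma.$$
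If the lemma fails, there is a sequence of interior times $s\to\infty$, with possibly varying $a,T'$, along which $F/\beta^2\to\infty$ and $F'\ge-o(\beta^2)$. We omit the index and pass to subsequences freely. By (3.5),
$$D\le Ce^{-s}\Phi(b)+o(\beta^2). \tag{3.7}$$

*Step 1: $D=O(\beta^2)$.* This is clear when $b\le\psi$. Suppose $b>\psi$. Then $f(v)\ge f(b)$ on half of $B_{1/2}$, so (3.6) and (3.7) give
$$e^{-2s}f(b)^2\le CD\le Ce^{-s}\Phi(b).$$
Since $\Phi/f^2\sim G$, we get $G(b)\ge cG(\psi)$. Hence $\Phi(b)\le C\Phi(\psi)$ by (2.2), and (3.7) proves the claim. In particular, by (3.3),
$$\|h\|_{L^2(B_1)}+\|v-b\|_{L^2(B_1)}\le C\beta. \tag{3.8}$$

*Step 2: $v$ concentrates.* Put $\lambda(y)=\big(G(v(y))/G(\psi)\big)^{1/2}$. We claim that $\inf_{B_{1/4}}\lambda\to0$.

Otherwise, along a subsequence, $q\le C\beta$ on $B_{1/4}$ by (2.2). Then (3.1), (3.8) and Caccioppoli's inequality give $\int_{B_{1/8}}|\nabla v|^2\le C\beta^2$. Also $\int_{r\ge1/8}|\nabla v|^2\rho\le64D$. Thus $F\le C\beta^2$, a contradiction.

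*Step 3: a bubble appears.* Let $y_0$ maximize $(\frac12-|y|)/\lambda(y)$ on $\overline B_{1/2}$. Set
$$d=\tfrac12-|y_0|,\qquad\lambda_0=\lambda(y_0),\qquad M=v(y_0).$$
Then $d/\lambda_0\to\infty$, and $\lambda\ge\lambda_0/2$ on $B_{d/2}(y_0)$. Since $\lambda_0\to0$,
$$(M-\psi)/\beta\to\infty. \tag{3.9}$$
By (2.2), the function $V(\xi)=(v(y_0+\lambda_0\xi)-M)/\ell(M)$ satisfies, on $B_{d/2\lambda_0}$,
$$V\le2,\qquad V(0)=0,\qquad-\Delta V=e^V+o(1)-\tilde h.$$
Here $o(1)$ is uniform, and $\tilde h(\xi)=\lambda_0^2h(y_0+\lambda_0\xi)/\ell(M)$. Since $\ell^2/G\sim\Phi$,
$$\|\tilde h\|_{L^2}^2\le\frac{C\lambda_0^2\beta^2}{\ell(M)^2}\le\frac{C\Phi(\psi)}{\Phi(M)}\to0.$$

On each fixed ball, $V$ is the sum of a function bounded in $H^2\subset L^\infty$ and a harmonic function. The harmonic part is bounded above and bounded at the origin, so Harnack's inequality bounds it locally. Thus $V$ converges locally uniformly to an entire solution of $-\Delta V_\infty=e^{V_\infty}$. By [CL], $\int e^{V_\infty}\ge8\pi$.

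Fix $\theta$ with $\max(1,p)<\theta<2$. For a sufficiently large fixed $R$, we eventually have $B_{R\lambda_0}(y_0)\subset B_{1/2}$ and
$$\int_{B_{R\lambda_0}(y_0)}q\ge4\pi\theta\,\ell(M). \tag{3.10}$$

*Step 4: the bubble pushes $b$ far below $\psi$.* Let $\hat v(\sigma)$ be the mean of $v$ over $\partial B_\sigma(y_0)$. For $R\lambda_0\le\sigma\le1/2$, (3.8) and (3.10) give
$$-2\pi\sigma\hat v'(\sigma)=\int_{B_\sigma(y_0)}(q-h)\ge4\pi\theta\,\ell(M)-C\beta\sigma.$$
We have $\hat v(R\lambda_0)\le M+2\ell(M)$. By (3.8), $\hat v(\sigma)\ge b-C\beta$ for some $\sigma\in[\frac14,\frac12]$. Integration gives
$$b\le M-(\theta-o(1))\,\ell(M)\log\lambda_0^{-2}+C\beta.$$
Now $\log\lambda_0^{-2}=\log(G(\psi)/G(M))\sim\int_\psi^M du/\ell(u)$, and
$$\ell(M)\int_\psi^M\frac{du}{\ell(u)}=\frac{M^p-\psi^p}{pM^{p-1}}\ge\frac{M-\psi}{\max(1,p)}.$$
Since $\theta>\max(1,p)$, there is $\delta>0$ such that
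$$0\le b\le\psi-\delta(M-\psi)+C\beta. \tag{3.11}$$

By (3.9) and (3.11), $(b-\psi)/\beta\to-\infty$. So $e^{-s}\Phi(b)=o(\beta^2)$ by (2.2), and (3.7) gives $D=o(\beta^2)$.

On the other hand, (3.11) and $\beta=o(\psi)$ give $\psi\le M\le C\psi$. Hence $\ell(M)\ge c\beta$, and (3.6) with (3.10) gives $D\ge c\beta^2$. This is a contradiction. ∎

### 3.3. Boundary times

At boundary times, (3.5) reads
$$F'\le-\tfrac1{64}D+C_1e^{-s}. \tag{3.12}$$
The next lemma is needed only when $p>1$.

**Lemma 7.** *For each $B>0$ there is $C_B$ such that, at large boundary times with $F\le B$ and $D\le1$, we have $F\le C_B(D+e^{-s})$.*

*Proof.* Let $I=\int|\nabla v|^2\rho$. Testing (3.1) with $v\rho$ and using (3.3) gives
$$\Big|I-\int vq\rho\Big|\le CD.$$
By (2.3), $\Phi(v)\le\frac14vf(v)+C$, so $F\ge\frac14I-C$. Together with (3.3), this gives $\|v\|_{H^1(B_1)}\le C_B$.

Since $p<2$, Trudinger's inequality yields $\int_{B_1}vq\le C_Be^{-s}$. By (3.4), $\int_{r\ge1}vq\rho\le CD$. Hence $F\le I/2\le C_B(D+e^{-s})$. ∎

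### 3.4. Proof of Proposition 5

Fix $s_0\ge1$ so large that the preceding results hold for $s\ge s_0$, and $e^{-s_0}\le T/4$. Let $\tau_0=e^{-s_0}/2$. Given $a,t,\tau$, take $T'=t+\tau$ and consider $s_0\le s\le|\log\tau|$.

The value $s_0$ corresponds to a time in $[T/4,T-\tau_0]$, so $F(s_0)\le C$ uniformly. By Lemma 6 and (3.12), $F'\le C_1e^{-s}$ whenever $F\ge As^\gamma$. Consequently,
$$F(s)\le C+A\max(s_0^\gamma,s^\gamma).$$
This proves the proposition if $\gamma\ge0$.

If $-1<\gamma<0$, it gives a uniform bound $F\le B$ with $B>0$. Lemmas 6 and 7 and (3.12) then provide $c'>0$ and $s_1\ge s_0$ such that
$$s\ge s_1,\quad F(s)\ge As^\gamma\quad\Longrightarrow\quad F'(s)\le-c's^\gamma.$$
Since $|\gamma|<1$, we can choose $s_2\ge s_1$ so large that $A'=2Bs_2^{|\gamma|}$ satisfies $A'\ge A$ and $A'|\gamma|<c's_2$.

For $s\le s_2$ we have $F<A's^\gamma$. At a first later time of equality we would have
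$$F'\le-c's^\gamma<(A's^\gamma)',$$
which is impossible. Thus $F\le A's^\gamma$ throughout. ∎

## 4. Proof of Theorem 3

The hypotheses, including the value of $\Lambda$, are invariant under the scaling $U\mapsto U(\lambda x,\lambda^2t)+2\log\lambda$. Let
$$N(t)=\sup_{\mathbb R^2\times(-\infty,t]}e^U.$$

**Step 1: derivative bounds.** For $i+k\ge1$,
$$|\partial_t^i\nabla^kU(x,t)|\le C(\Lambda,i,k)\,N(t)^{i+k/2}. \tag{4.1}$$
To see this, scale so that $N(t)=1$. Then (1.3) with $\tau=1$ bounds $\nabla U$ in $L^2$ of every unit ball at all earlier times. Each component of $\nabla U$ solves $Z_t=\Delta Z+e^UZ$, with $0\le e^U\le1$. Local parabolic estimates bound $\nabla U$, and bootstrapping gives (4.1). These bounds justify the integrations by parts below.

**Step 2: similarity variables.** For $a\in\mathbb R^2$ and $t_0\le0$, put
$$w(y,s)=U(a+e^{-s/2}y,\,t_0-e^{-s})-s,\qquad s\in\mathbb R.$$
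Then
$$w_s=\mathcal Lw+e^w-1,\qquad\mathcal L=\Delta-\tfrac12y\cdot\nabla.$$
Write $\langle g\rangle=\frac1{4\pi}\int g\rho$. By Jensen's inequality, $\langle w\rangle'\ge e^{\langle w\rangle}-1$. Since $\langle w\rangle$ is finite for all $s$, it follows that $\langle w\rangle\le0$. As $a$ and $t_0$ are arbitrary, this means
$$e^{\tau\Delta}U(\cdot,t)\le-\log\tau\qquad\text{whenever }t+\tau\le0. \tag{4.2}$$
By (1.3), the Giga–Kohn energy $E=\langle\frac12|\nabla w|^2-e^w+w\rangle$ therefore satisfies
$$E\le\frac\Lambda{4\pi},\qquad E'=-\langle w_s^2\rangle. \tag{4.3}$$

**Step 3: almost stationary implies almost zero.** We claim that for each $\eta>0$ there is $\varepsilon>0$, depending only on $\eta$, such that at any fixed $s$,
$$\langle w_s^2\rangle\le\varepsilon\quad\Longrightarrow\quad\langle w^2\rangle\le\eta. \tag{4.4}$$

We use a Pohozaev identity of the type in [GK1]. Let $H=r^2/2-2$, so that $\langle y\cdot\nabla g\rangle=\langle Hg\rangle$ and $\langle H\rangle=0$. Integration by parts gives
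$$\langle\mathcal Lw\;y\cdot\nabla w\rangle=-\tfrac14\langle r^2|\nabla w|^2\rangle,$$
$$\langle(e^w-1)\,y\cdot\nabla w\rangle=\langle He^w\rangle-\langle y\cdot\nabla w\rangle=\langle Hw_s\rangle.$$
Thus
$$\tfrac14\langle r^2|\nabla w|^2\rangle=\langle w_s\,(H-y\cdot\nabla w)\rangle.$$

Consider any sequence with $\langle w_s^2\rangle\to0$. The identity gives $\langle r^2|\nabla w|^2\rangle\to0$. By Lemma 4, $\langle(w-b)^2\rangle\to0$ for suitable constants $b$.

On the annulus $\mathcal A=\{1<r<2\}$ we have $w-b\to0$ in $H^1$. By Trudinger's inequality, $e^{w-b}\to1$ in $L^1(\mathcal A)$. Testing the equation with $\varphi\in C_c^\infty(\mathcal A)$, $\langle\varphi\rangle=1$, gives $\langle\varphi e^w\rangle\to1$. Hence $b\to0$, which proves (4.4).

**Step 4: $N(t)\le C/|t|$.** Fix $t_1<0$ and scale so that $N(t_1)=1$. We must bound $|t_1|$ in terms of $\Lambda$.

Choose $(a,t_0)$ with $t_0\le t_1$ and $e^{U(a,t_0)}\ge1/2$, and use it as the center. By (4.1), $E(0)\ge-C$. By (4.3), $\int_{-\infty}^0\langle w_s^2\rangle\,ds\le C$. Given $\eta>0$, (4.4) therefore provides $s\in[-C_\eta,0]$ with $\langle w(\cdot,s)^2\rangle\le\eta$, where $C_\eta$ depends only on $\eta$ and $\Lambda$.

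Let $\tau=e^{-s}$, and suppose $t_0+\tau/2\le0$. Apply (4.2) at time $t_0-\tau$, with $3\tau/2$ in place of $\tau$:
$$\frac1{6\pi}\int w(y,s)e^{-r^2/6}\,dy\le-\log\tfrac32.$$
By Cauchy–Schwarz, the left side has absolute value at most $C\sqrt\eta$, with $C$ absolute. For a small fixed $\eta$ this is impossible. Hence $|t_1|\le|t_0|<\tau/2\le e^{C_\eta}$.

**Step 5: the backward limit.** From now on take $(a,t_0)=(0,0)$. By Step 4 and (4.1), $e^w$ and all $\nabla^kw$ with $k\ge1$ are bounded on $\mathbb R^2\times\mathbb R$. The equation gives $|w_s|+|w_{ss}|\le C(1+r^2)$, so $\langle w_s^2\rangle$ is Lipschitz in $s$. It is integrable near $-\infty$ by (4.3), and therefore tends to zero there. By (4.4) and the derivative bounds,
$$w(\cdot,s)\to0\quad\text{in }C^2_{\rm loc}\qquad(s\to-\infty). \tag{4.5}$$

**Step 6: recovering the sign.** Fix $0<\delta<1$. The function $P=U_t-(1-\delta)e^U=\Delta U+\delta e^U$ satisfies
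$$P_t-\Delta P-e^UP=(1-\delta)e^U|\nabla U|^2\ge0.$$
Its rescaling $J=e^{-s}P=\Delta w+\delta e^w$ is bounded and satisfies $J_s\ge\mathcal LJ+(e^w-1)J$. So $\zeta=\max(-J,0)$ obeys
$$\tfrac12\langle\zeta^2\rangle'\le-\langle|\nabla\zeta|^2\rangle+C_2\langle\zeta^2\rangle. \tag{4.6}$$

By (4.5), for each $R$ there is $s_R$ such that $\zeta=0$ in $B_R$ for $s\le s_R$. Moreover,
$$\langle H\zeta^2\rangle=2\langle\zeta\,y\cdot\nabla\zeta\rangle\le\tfrac14\langle r^2\zeta^2\rangle+4\langle|\nabla\zeta|^2\rangle.$$
Hence $\langle|\nabla\zeta|^2\rangle\ge(R^2/16-1/2)\langle\zeta^2\rangle$ for $s\le s_R$. For large $R$, (4.6) then gives $\langle\zeta^2\rangle'\le-\langle\zeta^2\rangle$ on $(-\infty,s_R]$. As $\langle\zeta^2\rangle$ is bounded, it vanishes there. By (4.6), it vanishes for all $s$.

Letting $\delta\to0$ gives $\Delta U\ge0$. A subharmonic function on $\mathbb R^2$ that is bounded above is constant. Thus $U$ depends only on $t$ and solves $U'=e^U$. ∎

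## 5. Proof of Theorem 1

### 5.1. Rescaling

Given $x_j\in\overline\Omega$, $t_j\to T$ and $M_j\to\infty$, put $\lambda_j^2=G(M_j)$, $\ell_j=\ell(M_j)$, $\Omega_j=(\Omega-x_j)/\lambda_j$, and
$$U_j(x,t)=\frac{u(x_j+\lambda_jx,\ t_j+\lambda_j^2t)-M_j}{\ell_j}.$$
We extend $u$ by zero, so that $U_j=-M_j/\ell_j\to-\infty$ outside $\Omega_j$. Define
$$f_j(z)=\frac{\lambda_j^2}{\ell_j}f(M_j+\ell_jz),\qquad\Phi_j(z)=\frac{\lambda_j^2}{\ell_j^2}\Phi(M_j+\ell_jz).$$
Then $\partial_tU_j=\Delta U_j+f_j(U_j)$ in $\Omega_j$. By (2.1) and (2.2), on each range $-M_j/\ell_j\le z\le Z$ both $f_j$ and $\Phi_j$ converge uniformly to $e^z$, and $f_j'$ is uniformly bounded.

Proposition 5 and the last relation in (2.1) give a constant $\Lambda$ with the following property. For every $R\ge1$ and all large $j$,
$$\int_{\Omega_j}\Big(\tfrac12|\nabla U_j|^2-\Phi_j(U_j)\Big)(x,t)\,e^{-|x-a|^2/4\tau}\,dx\le\Lambda \tag{5.1}$$
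for $a\in\overline\Omega_j$, $1/R\le\tau\le R$, and all $t\ge-R$ at which $U_j$ is defined.

Write $Q_R=B_R\times(-R^2,0]$. The next lemma applies equally around any center $(x,t)$ with $x\in\overline\Omega_j$.

**Lemma 8.** *Suppose $U_j\le C$ in $Q_R$ and $\int_{B_R}|\nabla U_j(\cdot,t)|^2\le C$ for $-R^2<t\le0$. Then $\nabla U_j$ is uniformly bounded in a Hölder norm on $Q_{R/8}\cap(\overline\Omega_j\times\mathbb R)$. If $B_{R/4}\subset\Omega_j$, the same holds for $D^2U_j$.*

*Proof.* If $B_{R/4}\subset\Omega_j$, apply interior estimates to the equation $Z_t=\Delta Z+f_j'(U_j)Z$, satisfied by the components of $\nabla U_j$.

Otherwise, $W_j=U_j+M_j/\ell_j\ge0$ vanishes on a fixed fraction of $B_R$. By Poincaré's inequality, it is bounded in $L^2(B_R)$ at each time. It satisfies $\partial_tW_j-\Delta W_j\le C$ in distributions in $Q_R$, so it is bounded in $Q_{R/2}$. Calderón–Zygmund estimates up to the boundary finish the proof. ∎

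**Lemma 9.** *Let $t_*\ge0$, and suppose that the $U_j$ are defined and uniformly bounded above for all times up to and including $t_*$. Then $\nabla U_j$ is locally uniformly bounded for $t\le t_*$. If also $U_j(0,0)\to z\in\mathbb R$, then $\Omega_j\to\mathbb R^2$ and*
$$U_j\to-\log(e^{-z}-t)\quad\text{in }C^{2,1}_{\rm loc}(\mathbb R^2\times(-\infty,t_*]).$$

*Proof.* Since $\Phi_j(U_j)$ is bounded, (5.1) and Lemma 8 give the gradient bound. If $U_j(0,0)$ is bounded, this bound and $M_j/\ell_j\to\infty$ force $\operatorname{dist}(0,\partial\Omega_j)\to\infty$.

By Lemma 8 and the equation, every subsequence has a further subsequence converging in $C^{2,1}_{\rm loc}$ to a solution of $U_t=\Delta U+e^U$ that is bounded above. Fatou's lemma for the gradient term and dominated convergence for the other term turn (5.1) into (1.3). Theorem 3, after a time shift, and $U(0,0)=z$ identify the limit. ∎

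### 5.2. The blow-up rate

When $\|u(t)\|_\infty\ge u_*$, comparison with the ODE gives
$$G(\|u(t')\|_\infty)\ge G(\|u(t)\|_\infty)-(t'-t)\qquad(t\le t'<T). \tag{5.2}$$
Letting $t'\to T$ shows that $G(\|u(t)\|_\infty)\le T-t$.

For large $M$, let $t(M)$ be the first time at which $\|u\|_\infty=M$. Then $t(M)\to T$ as $M\to\infty$. Fix $0<\varepsilon<1/2$ and define $M^+>M$ by $G(M^+)=(\frac12+\varepsilon)G(M)$. We claim that for all large $M$,
$$t(M^+)\le t(M)+\tfrac12G(M). \tag{5.3}$$

Take any sequence $M_j\to\infty$, let $t_j=t(M_j)$, and choose $x_j$ so that $U_j(0,0)\to0$. We have $U_j\le0$ for $t\le0$. By (5.2) and (2.2), $U_j$ is defined and at most $1$ up to $t=1/2$, for large $j$. Lemma 9 gives $U_j(0,\frac12)\to\log2$. By (2.2),
$$\frac{G\big(u(x_j,\,t_j+\frac12G(M_j))\big)}{G(M_j)}\to\frac12,$$
which proves (5.3).

Iterating (5.3), we obtain
$$T-t(M)\le\tfrac12G(M)\sum_{k\ge0}\big(\tfrac12+\varepsilon\big)^k=\frac{G(M)}{1-2\varepsilon}.$$
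For $t$ near $T$, take $M=\|u(t)\|_\infty$. Since $t(M)\le t$,
$$(1-2\varepsilon)(T-t)\le G(\|u(t)\|_\infty)\le T-t.$$
As $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

## 6. Proof of Theorem 2

We keep the notation of Section 5.1. Note that $\ell_j^2/\lambda_j^2\sim\Phi(M_j)$ and $\ell_j/\lambda_j^2\sim f(M_j)$.

**Step 1: a global gradient bound.** We show that
$$\|\nabla u(t)\|_\infty^2=o\big(\Phi(G^{-1}(T-t))\big)\qquad(t\to T). \tag{6.1}$$
Take any $x_j\in\overline\Omega$ and $t_j\to T$, and let $M_j=G^{-1}(T-t_j)$. It suffices to show that $\nabla U_j(0,0)\to0$ along a subsequence.

By Theorem 1, the $U_j$ are uniformly bounded above for $t\le0$, and $\sup_xU_j(x,t)\to-\log(1-t)$ for each such $t$. If $U_j(0,0)$ has a bounded subsequence, Lemma 9 gives the conclusion.

Suppose instead that $U_j(0,0)\to-\infty$. By Lemmas 8 and 9, $U_j-U_j(0,0)$ is locally bounded. Its variation in time is controlled by the equation if $\operatorname{dist}(0,\partial\Omega_j)\to\infty$, and by the gradient bound and the boundary condition if this distance stays bounded. Hence $f_j(U_j)\to0$ locally uniformly.

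A subsequence of $U_j-U_j(0,0)$ therefore converges, with its gradient, to an ancient solution $W$ of the heat equation. Its spatial domain is either the plane, or a half-plane on whose boundary $W$ is constant. In the second case, subtract this constant and extend by odd reflection. By (5.1), for large $R$,
$$\int_{B_R}|\nabla W(\cdot,t)|^2\le C\Big(1+\frac{R^2}{1-t}\Big)\qquad(t\le0).$$
The mean value inequality for the heat equation now gives
$$|\nabla W(0,0)|^2\le CR^{-4}\iint_{Q_R}|\nabla W|^2\le CR^{-2}\log R\to0.$$
This proves (6.1).

**Step 2: a local upper bound.** Suppose $U_j(0,0)\le0$, and $|\nabla U_j|\le L$ on $\{U_j\le1,\ -1\le t\le0\}$. We claim that $U_j<1$ in $Q_R$ for some $R=R(L)\in(0,1)$ and all large $j$.

The function $Y=\min(U_j,1)$ is $L$-Lipschitz in $x$. Suppose $Y(x_1,t_1)=1$ at a point of $Q_R$. Then $B_2\subset\Omega_j$ for large $j$, and $Y$ is a supersolution of the heat equation there.

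Choose $0\le\varphi\in C_c^\infty(B_R)$ with $\int\varphi=1$ and $\int|\nabla\varphi|\le C/R$. Then $\frac d{dt}\int Y\varphi\ge-CL/R$. Integrating from $t_1$ to $0$ and using the Lipschitz bound gives $Y(0,0)\ge1-CLR$. For small $R$ this contradicts $Y(0,0)\le0$.

**Step 3: the first estimate in (1.2).** Suppose that $\Gamma=|\nabla u|^2-\varepsilon\Phi(u)$ is unbounded above. Choose $(x_j,t_j)$, with $t_j\to T$, such that
$$\Gamma(x_j,t_j)\ge\tfrac12\sup_{\overline\Omega\times[T/2,t_j]}\Gamma\to\infty.$$
Define $M_j$ by $\varepsilon\Phi(M_j)=|\nabla u(x_j,t_j)|^2$. Then $U_j(0,0)\le0$, $|\nabla U_j(0,0)|^2\to\varepsilon$, and
$$|\nabla U_j|^2\le\varepsilon\Phi_j(U_j)+2\varepsilon\Phi_j(0)\qquad(-1\le t\le0).$$

By Step 2 and Lemma 8, the gradients are equicontinuous near $(0,0)$. So there is a fixed $\sigma>0$ with $|\nabla U_j(0,-\sigma)|^2\ge\varepsilon/2$ for large $j$. At the times $t_j'=t_j-\sigma G(M_j)\to T$, this says
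$$|\nabla u(x_j,t_j')|^2\ge c\,\Phi(M_j).$$
But $T-t_j'\ge\sigma G(M_j)$, so $\Phi(G^{-1}(T-t_j'))\le C\Phi(M_j)$ by (2.2). This contradicts (6.1).

**Step 4: the second estimate in (1.2).** Take any points with $M_j=u(x_j,t_j)\to\infty$. By Step 3, $\nabla U_j\to0$ uniformly on $\{U_j\le1,\ -1\le t\le0\}$. By Step 2, $\nabla U_j\to0$ uniformly in a fixed cylinder $Q_R$.

Since $U_j(0,0)=0$, we have $B_R\subset\Omega_j$ for large $j$. Lemma 8 and interpolation give $D^2U_j(0,0)\to0$. Hence $u_t-f(u)=\Delta u=o(f(u))$ at $(x_j,t_j)$, as required.

**Step 5: the consequences.**

(a) Integrating $|\nabla u|\le C\sqrt{1+\Phi(u)}$ from a nearest boundary point gives
$$\int_0^{u(x,t)}\frac{d\xi}{\sqrt{1+\Phi(\xi)}}\le C\operatorname{dist}(x,\partial\Omega).$$
Thus $u\le1$ in a fixed neighborhood of $\partial\Omega$ for $t\ge T/2$.

(b) Once $u(x,t)>\max(C_{1/2},u_*)$ with $t\ge T/2$, we have $u_t(x,\cdot)\ge f(u_*)/2$ at all later times. Taking the supremum over $x$ proves (b).

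(c) Put $g=G(u)$. By (1.2) and $f^2G\sim\Phi$, for each $\varepsilon\in(0,1)$ there is $\eta>0$ such that
$$|g_t+1|+|\nabla\sqrt g|\le\varepsilon\qquad\text{wherever }g\le\eta.$$
Choose $(x_k,t_k)\to(a,T)$ with $g(x_k,t_k)\to0$. Integrate backward in time at $x_k$ and let $k\to\infty$. For $t$ near $T$, this gives
$$|g(a,t)-(T-t)|\le\varepsilon(T-t).$$
For $|y|\le R$ and $t$ near $T$, the gradient bound then gives
$$\Big|\sqrt{g(a+y\sqrt{T-t},t)}-\sqrt{g(a,t)}\Big|\le\varepsilon R\sqrt{T-t}.$$
Since $\varepsilon$ is arbitrary, (c) follows. ∎
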